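\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{assump}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathcal F}
\newcommand{\FT}{\mathsf F}
\newcommand{\En}{\mathcal E}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\loss}{\operatorname{loss}}
\newcommand{\wn}[1]{[\![#1]\!]}

\begin{document}

\title{\Large\bf Finite-Sample Valid Inference For General Factorial Designs And Its Price}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Studentized permutation tests for factorial designs keep their level at a fixed sample size if the data are exchangeable. On the rest of the null hypothesis their guarantee is only asymptotic. We show that a finite-sample guarantee on the whole hypothesis is available, without first-order loss, for every estimand that is Hadamard differentiable with respect to a bounded function class with finite uniform entropy integral. Adding one data-dependent term to a Wald-type or bootstrap $p$-value makes it valid for all sample sizes and all distributions. This term tends to zero wherever the estimand is differentiable with a nondegenerate limit. The result covers rank effects, survival curves, nonlinear functions of quantiles and whole quantile curves. For contrasts of quantiles we also determine what validity costs beyond the first order: the smallest possible loss of power of a one-sided test is of exact order $n^{-1/3}(\log n)^{-1/6}$.
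\end{abstract}

\section{Introduction}

A hypothesis of no main or interaction effect restricts a few features of the group distributions and leaves everything else free. A successful way to test it is to permute a studentized statistic (Chung and Romano, 2013; Pauly et al., 2015). Ditzhaus, Fried and Pauly (2019) developed this method for quantile contrasts, and it has since been carried to further estimands such as median survival times (Ditzhaus, Dobler and Pauly, 2020). These tests are exact if all groups have the same distribution. For heterogeneous groups, which are the reason for studentizing, the level is controlled only in the limit and under regularity conditions. Choosing other transformations does not help in general, since many common hypotheses admit no randomization test (Dutz and Zhang, 2025).

Ideally, a test would keep its level under \emph{every} distribution in the hypothesis and at \emph{every} sample size, and still have the asymptotic power of the Wald-type test. For unrestricted means this is impossible (Bahadur and Savage, 1956). For bounded means it was achieved by Romano and Wolf (2000), who pointed to extensions and later treated the variance (Romano and Wolf, 2002). See Austern and Mackey (2022) and Ming et al.\ (2026) for recent intervals of this kind. Derumigny et al.\ (2025) cover means and least squares coefficients under moment bounds. They also give a generic construction, which starts from a procedure that is asymptotically exact \emph{uniformly} over the model. The delta method does not supply such a procedure over all distributions. For quantiles, projecting exact sign-based regions is valid but conservative (Chernozhukov et al., 2009), while refined intervals such as those of Goldman and Kaplan (2018) need smooth densities. We know of no result for general differentiable estimands, and of none on the unavoidable loss of power for quantile contrasts. This paper provides
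\begin{itemize}
\item[(i)] a calibration that makes any $p$-value valid for all sample sizes and all distributions,
\item[(ii)] a proof that it is asymptotically negligible for Wald-type and bootstrap procedures at every regular point of a Hadamard differentiable estimand, of finite or infinite dimension,
\item[(iii)] the exact order, $n^{-1/3}(\log n)^{-1/6}$, of the power that a valid one-sided test of a quantile contrast has to give up.
\end{itemize}

For (i) and (ii) we start from the idea of guarding only against distributions that are compatible with the data. It is due to Berger and Boos (1994) and Silvapulle (1996); see also Loh (1987) and McCloskey (2017). Romano and Wolf (2000) applied it with a Kolmogorov--Smirnov band. Two changes make it work in general. We test the oscillation of the empirical process as well as its size, so that the surviving distributions form an asymptotically compact set on the $\sqrt n$-scale. And we test each candidate distribution at a level equal to the size distortion that it causes. The first change removes the need for uniform differentiability, and the second removes the need for a rate of convergence. For (iii) we combine a deconvolution kernel (Stefanski and Carroll, 1990) with an unbiased estimate of local roughness. The lower bound is a second-order version of the mixture method (Ingster and Suslina, 2003).

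Section~\ref{sec:setup} introduces the model and examples. Section~\ref{sec:cal} contains the calibration and its first-order theory. Section~\ref{sec:price} treats the loss of power, and Section~\ref{sec:dis} discusses limitations. The proofs are in the appendix.

\section{The set-up}\label{sec:setup}

We observe independent random elements
\[
X_{ij}\sim P_i\qquad(i=1,\dots,k;\ j=1,\dots,n_i)
\]
of a Polish space $\mathcal X$. The vector $P=(P_1,\dots,P_k)$ ranges over the set $\mathcal P$ of \emph{all} $k$-tuples of Borel probability measures, and $\widehat P$ is the tuple of empirical measures. Limits refer to $n=\sum_i n_i\to\infty$ with $n_i/n\to\kappa_i>0$. An estimand is a map $\psi$ from $\mathcal P$ into a normed space $\mathbb B$. Where it has no natural value, it may be defined arbitrarily. We test $\psi(P)=\theta$ and obtain confidence regions by inversion.

Distances between distributions are measured by a function class, which is fixed throughout Sections~\ref{sec:setup} and~\ref{sec:cal}.

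\begin{assump}\label{a:class}
$\F$ is a countable, measure-determining class of Borel functions $\mathcal X\to[-1,1]$ that contains the constant $1$. Its covering numbers satisfy $\int_0^1\sup_\nu\{\log N(\varepsilon,\F,L_2(\nu))\}^{1/2}d\varepsilon<\infty$, where $\nu$ runs over the finitely discrete probability measures.
\end{assump}

Bounded VC classes satisfy the entropy condition. We identify $P$ with the function $(i,f)\mapsto P_if$, and $\|\cdot\|$ denotes the supremum norm for such functions. Put
\[
\|P-Q\|_*=\max_i\sup_{f,g\in\F}|(P_i-Q_i)(fg)|,\qquad
\osc_P(h,\eta)=\max_i\sup_{P_i(f-g)^2\le\eta}|h(i,f)-h(i,g)|.
\]
Let $\mathbb D_P$ be the space of bounded $h$ with $\osc_P(h,\eta)\to0$ as $\eta\downarrow0$, and let $\G_{n,Q}=\sqrt n(\widehat P-Q)$. The products $fg$ inherit the entropy condition. By Theorems 2.14.1 and 2.8.3 of van der Vaart and Wellner (1996), cited as VW below, $\F$ is totally bounded in every $L_2(P_i)$ and, for every $\varepsilon>0$,
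\begin{equation}\label{e:emp}
\sup_n\sup_{Q\in\mathcal P}E_Q\|\G_{n,Q}\|_*<\infty,\qquad
\lim_{\eta\downarrow0}\limsup_{n}\sup_{Q\in\mathcal P}{\Pr}_Q\{\osc_Q(\G_{n,Q},\eta)>\varepsilon\}=0.
\end{equation}
Under $P$, the process $\G_{n,P}$ converges weakly to a centered Gaussian element $\G$ of $\mathbb D_P$.

The next assumption is the usual condition of the functional delta method. It concerns a single point $P$, and it is never needed for validity.

\begin{assump}\label{a:diff}
There is a continuous linear map $\dot\psi:\mathbb D_P\to\mathbb B$ such that $\{\psi(Q_m)-\psi(P)\}/t_m\to\dot\psi(h)$ whenever $0<t_m\to0$, $Q_m\in\mathcal P$, $h\in\mathbb D_P$ and $\|(Q_m-P)/t_m-h\|\to0$.
\end{assump}

\subsection{Examples of specific estimands}

In the first two examples the data are real, with distribution functions $F_i$, and $\F$ consists of $1$ and the indicators of $(-\infty,x]$ for rational $x$. In all examples, multiplying by a contrast matrix gives main and interaction effects.
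\begin{itemize}
\item \emph{Rank effects.} The Mann--Whitney effects $\int F_i\,dF_{i'}$ and their averages satisfy Assumption~\ref{a:diff} everywhere (VW, Lemma 3.9.17). This includes the nonparametric Behrens--Fisher problem.
\item \emph{Quantiles.} Smooth functions of finitely many quantiles satisfy it if the $F_i$ have positive derivatives there (VW, Lemma 3.9.20). Besides linear contrasts, this covers ratios of interquartile ranges and the coefficient of quartile variation. Quantile curves on a compact subinterval of $(0,1)$ are covered under continuous positive densities (VW, Lemma 3.9.23).
\item \emph{Censored data.} Take the half-line indicators separately for censored and uncensored times. The Kaplan--Meier functional on $[0,\tau]$ satisfies the assumption if being at risk at $\tau$ has positive probability (VW, Example 3.9.31). So do restricted mean survival times.
\item \emph{Moments.} Smooth functions of finitely many moments of bounded variables, such as correlations, satisfy it once the rescaled monomials are included in $\F$.
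\end{itemize}

\section{Calibrated test}\label{sec:cal}

Let $\widehat p_n(\theta)\in[0,1]$ be any nominal $p$-value for the hypothesis $\psi=\theta$. We only assume that $\widehat p_n(\psi(Q))$ is jointly Borel in $Q$ and the data. Its \emph{size distortion} at $Q$ is the nonrandom number
\[
d_n(Q)=\sup_{0\le u\le1}\bigl[{\Pr}_Q\{\widehat p_n(\psi(Q))\le u\}-u\bigr]\in[0,1].
\]
Adding $\sup_Qd_n(Q)$ to $\widehat p_n$ would restore validity, but this supremum need not be small. For the two-sided bootstrap test of a mean it tends to one, as the Bernoulli law with parameter $n^{-2}$ shows.

We therefore measure how well $Q$ fits the data. By \eqref{e:emp} we can fix numbers $\eta_l>0$ with
\begin{equation}\label{e:eta}
\limsup_n\sup_{Q\in\mathcal P}{\Pr}_Q\{\osc_Q(\G_{n,Q},\eta_l)>1/l\}<4^{-l}\qquad(l=1,2,\dots).
\end{equation}
They depend neither on $\psi$ nor on the true distribution. Set $T_0(Q)=\|\G_{n,Q}\|_*$ and $T_l(Q)=\osc_Q(\G_{n,Q},\eta_l)$ for $l\ge1$. Let $\pi_{n,l}(Q)$ be the probability under $Q$ that $T_l(Q)$ is at least its observed value. These exact $p$-values are combined into $\pi_n(Q)=\inf_{l\ge0}2^{l+1}\pi_{n,l}(Q)$. The \emph{calibrated $p$-value} is
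\begin{equation}\label{e:cal}
\widehat p^{\,c}_n(\theta)=\min\{1,\ \widehat p_n(\theta)+2\widehat d_n\},\qquad\text{where}\quad
\widehat d_n=\sup_{Q\in\mathcal P}\min\{d_n(Q),\pi_n(Q)\}.
\end{equation}
A distribution thus matters only if it both distorts the test and fits the data. The sets $\{\widehat d_n>t\}$ are projections of Borel sets, so $\widehat d_n$ is universally measurable.

Call a sequence $(Q_n)$, indexed by any infinite set of sample sizes, \emph{local at $P$ with direction $h\in\mathbb D_P$} if $\sqrt n\|Q_n-P\|_*$ is bounded and $\|\sqrt n(Q_n-P)-h\|\to0$. The constant sequence $P$ is an example.

\begin{theorem}\label{t:cal}
Let Assumption~\ref{a:class} hold.
\begin{itemize}
\item[(a)] For all sample sizes, all $Q\in\mathcal P$ and all $\alpha\in(0,1)$, we have $\Pr_Q\{\widehat p^{\,c}_n(\psi(Q))\le\alpha\}\le\alpha$.
\item[(b)] Let $P$ be such that $d_n(Q_n)\to0$ for every sequence that is local at $P$. Then $\widehat d_n\to0$ in probability under $P$, under every sequence local at $P$, and under every sequence contiguous to $P$.
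\end{itemize}
\end{theorem}

\subsection{Bootstrap and Wald-type procedures}

Write $\Delta_n(\theta)=\sqrt n\{\psi(\widehat P)-\theta\}$. Let $\Gamma:\mathbb B\to\R$ be continuous, for instance a norm for a simultaneous band or a linear functional for a one-sided test. We assume that $\Gamma(\sqrt n\{\psi(Q')-\psi(Q)\})$ is Borel in $(Q,Q')$. Let $\mathcal L_n(Q)$ be the law of $\Gamma(\Delta_n(\psi(Q)))$ under $Q$. The \emph{bootstrap $p$-value} is the mass that $\mathcal L_n(\widehat P)$ gives to $[\Gamma(\Delta_n(\theta)),\infty)$.

For a Borel estimand with values in $\R^r$ we also consider the Wald-type statistic. Its covariance estimator should not need moments. Let $m_n(v,Q)$ be the lower median of $|v'\Delta_n(\psi(Q))|$ under $Q$, divided by $\Phi^{-1}(3/4)$. With the unit vectors $e_a$, define
\[
\Sigma_n(Q)_{ab}=\tfrac14\{m_n(e_a+e_b,Q)^2-m_n(e_a-e_b,Q)^2\},\qquad
S_n(\theta)=\Delta_n(\theta)'\Sigma_n(\widehat P)^{-1}\Delta_n(\theta).
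\]
The \emph{Wald $p$-value} is the upper $\chi^2_r$ tail probability at $S_n(\theta)$. We set it to $1$ if $\Sigma_n(\widehat P)$ is not positive definite.

\begin{theorem}\label{t:delta}
Let Assumption~\ref{a:class} hold, and let $\widehat p_n$ be the bootstrap or the Wald $p$-value. For every $\alpha\in(0,1)$ the region
\[
\{\theta:\widehat p^{\,c}_n(\theta)>\alpha\}=\{\theta:\widehat p_n(\theta)>\alpha-2\widehat d_n\}
\]
has coverage at least $1-\alpha$ for all sample sizes and all distributions. Let $P$ satisfy Assumption~\ref{a:diff}. In the bootstrap case suppose that the law of $\Gamma(\dot\psi(\G))$ has no atoms. In the Wald case suppose that $\Sigma=\operatorname{Cov}\dot\psi(\G)$ is nonsingular. Then $\widehat d_n\to0$ in probability under $P$ and under all sequences that are local at $P$ or contiguous to $P$.
\end{theorem}

The valid region is thus the ordinary one, computed at a nominal level that converges to the desired level. The procedure does not have to know at which points $\psi$ is differentiable. For $r=1$ the Wald version is
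\[
\psi(\widehat P)\pm\{\Phi^{-1}(1-\alpha/2)+o_p(1)\}(\Sigma/n)^{1/2}.
\]
Here $\Sigma$ is the nonparametric efficiency bound, because Hadamard differentiable maps preserve the efficiency of $\widehat P$ (van der Vaart, 1998, Section 25.7).

\subsection{Local alternatives}

\begin{cor}\label{c:local}
In the Wald case of Theorem~\ref{t:delta}, the test $1\{\widehat p^{\,c}_n(\theta)\le\alpha\}$ is consistent at $P$ if $\psi(P)\ne\theta$. Let $\psi(P)=\theta$, and let the data follow a local sequence with direction $h$. Then the calibrated and the uncalibrated test agree with probability tending to one. Their power tends to $\Pr\{\chi^2_r(\delta)>\chi^2_{r,1-\alpha}\}$, with noncentrality $\delta=\dot\psi(h)'\Sigma^{-1}\dot\psi(h)$.
\end{cor}

Suppose that a studentized permutation $p$-value $\widehat p_n^{\,\pi}$ differs from the Wald $p$-value by $o_p(1)$, as in Ditzhaus, Fried and Pauly (2019). Then $\max\{\widehat p_n^{\,\pi},\widehat p_n^{\,c}\}=\widehat p_n^{\,\pi}+o_p(1)$. This maximum keeps the conditional guarantee of the permutation test under exchangeability, and it is valid on the entire hypothesis.

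\section{Second-order results for quantile contrasts}\label{sec:price}

We now ask how small the loss of power can be. Let the data be real, and let $q_i$ be a $p_i$-quantile of $F_i$, that is, $F_i(q_i-)\le p_i\le F_i(q_i)$ with $p_i\in(0,1)$. Consider the hypothesis $\sum_ic_iq_i\le0$ with at least two nonzero coefficients. Examples are a difference of medians and any single main or interaction contrast. We drop the groups with $c_i=0$, multiply the other groups by $c_i$, and replace $p_i$ by $1-p_i$ if $c_i<0$. So let $k\ge2$ and $\psi=q_1+\dots+q_k$.

Let $\mathcal H_0$ contain all $F=(F_1,\dots,F_k)$ for which some choice of quantiles gives $\psi\le0$. Fix $\alpha\in(0,1)$ and put $z=\Phi^{-1}(1-\alpha)$. A possibly randomized test $\varphi$ is \emph{valid} if $E_F\varphi\le\alpha$ for all $F\in\mathcal H_0$.

Power is assessed at smooth alternatives only. Put $p_*=\min_i\min\{p_i,1-p_i\}$ and fix $L\ge4/p_*$. Let $\mathcal S$ be the set of $F$ such that each $F_i$ has, on $[q_i-1/L,q_i+1/L]$, an $L$-Lipschitz density $f_i$ with values in $[1/L,L]$. The loss relative to the Gaussian power curve of the Wald test is
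\[
\loss_n(\varphi)=\sup_{F\in\mathcal S,\ \psi(F)\ge0}\Bigl\{\Phi\Bigl(\frac{\psi(F)}{\sigma_n(F)}-z\Bigr)-E_F\varphi\Bigr\},\qquad
\sigma_n^2(F)=\sum_{i=1}^k\frac{p_i(1-p_i)}{n_if_i(q_i)^2}.
\]

\begin{theorem}\label{t:price}
Let $r_n=n^{-1/3}(\log n)^{-1/6}$. There are $0<c<C<\infty$, depending only on $k,\alpha,L$ and the $p_i,\kappa_i$, such that the following holds for all large $n$.
\begin{itemize}
\item[(a)] Some valid test has $\loss_n(\varphi)\le Cr_n$.
\item[(b)] Every valid test has $\loss_n(\varphi)\ge cr_n$. This remains true if the level is required only at those $F\in\mathcal H_0$ whose densities are bounded by $2$, and are positive and infinitely differentiable near the quantiles.
\item[(c)] Some test with level $\alpha$ on $\mathcal H_0\cap\mathcal S$ has $\loss_n(\varphi)\le Cn^{-0.35}$.
\end{itemize}
\end{theorem}

The exponent in (c) is not optimized. Its role is to show that the loss $r_n$ is caused by insisting on validity without a known smoothness bound. In the language of Hodges and Lehmann (1970), this insistence costs of the order of $n^{2/3}(\log n)^{-1/6}$ observations. The phenomenon needs two groups: for $k=1$ the sign test is valid, and its loss is $O(n^{-1/2})$ by the Berry--Esseen theorem.

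The rate has an informal explanation. Measure both axes of a distribution function in standard errors. A ripple of height $\varepsilon$ and frequency $\lambda$ at the quantile moves that quantile by $\varepsilon$. The hypothesis does not fix the individual quantiles, so the position of the ripple is known only up to a Gaussian error. This error hides the linear trace of the ripple once $\lambda$ is of order $(\log n)^{1/2}$. What remains visible is a $\chi^2$-divergence of order $n\varepsilon^4\lambda$. Equating it to $\varepsilon$ gives $r_n$.

\subsection{A penalized test}\label{sec:test}

The test for part (a) removes low-frequency ripples by deconvolution and charges a penalty for the others. Put
\[
R=n^{0.01},\quad\zeta=n^{-0.2},\quad J=n^{0.4},\quad\mu=n^{1/3},\quad\Lambda=\frac{(\log n)^{1/2}}{20},\quad\rho(y)=(1+y^2)^{-250}.
\]

\emph{Standardization.} Set aside $m=\lceil n^{0.65}\rceil$ pilot observations in each group. Take the fraction of them that lie within $m^{-1/3}$ of their sample $p_i$-quantile, divide by $2m^{-1/3}$, and truncate to $[1/L,L]$. Call the result $\bar f_i$. With $N_i=n_i-m$, put
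\[
s_i=\{p_i(1-p_i)/N_i\}^{1/2},\qquad\tau_i=s_i/\bar f_i,\qquad\tau^2=\sum_i\tau_i^2,\qquad a_i=\tau_i/\tau.
\]
For the remaining observations let $Y_{ij}=X_{ij}/\tau_i$. Let $\widehat y_i$ be their sample $p_i$-quantile, and let $\widehat H_i(y)=(N_i^{-1}\#\{j:Y_{ij}\le y\}-p_i)/s_i$.

\emph{Screening.} Let $\Omega_n$ be the event that, for every $i$,
\begin{itemize}
\item[(S1)] $|\widehat H_i(y)-(y-\widehat y_i)|\le\zeta$ whenever $|y-\widehat y_i|\le2R$, and
\item[(S2)] every closed interval of length $1/J$ in this range has $\widehat H_i$-mass at most $2/J$.
\end{itemize}

\emph{Statistic.} Write $\FT u(\omega)=\int e^{-\mathrm i\omega y}u(y)\,dy$, and fix a smooth even $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Define real Schwartz functions $w_i$ and $A$ by
\[
\FT w_i(\omega)=\chi(\omega/\Lambda)e^{\mathrm i\omega a_iz+(1-a_i^2)\omega^2/2},\qquad
\FT A(\omega)=|\omega|^{-1/3}\{\chi(\omega/(2J))-\chi(2\omega/\Lambda)\}.
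\]
With $\mathcal K_x(u,v)=\int\rho(y-x)A(y-u)A(y-v)\,dy$, set
\begin{align*}
U_i(x)&=\frac1{s_i^2N_i(N_i-1)}\sum_{j\ne l}\mathcal K_x(Y_{ij},Y_{il}),\\
T&=\sum_ia_i\int w_i(y-\widehat y_i)\{y-\widehat H_i(y)\}\,dy-\mu\sum_iU_i(\widehat y_i).
\end{align*}
The test rejects if $\Omega_n$ occurs and $T>z+C_0r_n$. The constant $C_0$ and a minimal sample size are determined in the proof. Below that sample size the test does not reject.

\section{Discussion}\label{sec:dis}

A finite-sample guarantee does not have to be confined to exchangeable data. For the estimands of Section~\ref{sec:setup} it can be extended to all distributions at no first-order cost. Some restriction like the boundedness of $\F$ is necessary, by the theorem of Bahadur and Savage (1956). For quantile contrasts there is a second-order cost, and Theorem~\ref{t:price} identifies its order.

These results describe what is statistically possible, and we make no claim about power in small samples. The supremum in \eqref{e:cal} is infinite-dimensional and we give no algorithm for it, although any upper bound preserves validity. The test of Section~\ref{sec:test} is explicit up to two constants, but its tuning was chosen for the proof. Theorem~\ref{t:price} concerns one-sided hypotheses with one quantile per group. We have not determined the exact order of the loss for two-sided or multivariate hypotheses.

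\appendix
\section{Proofs}

\subsection{Proof of Theorem~\ref{t:cal}}

(a) A union bound gives $\Pr_Q\{\pi_n(Q)<\beta\}\le\sum_l2^{-l-1}\beta=\beta$ for all $\beta>0$. Hence $\Pr_Q\{\pi_n(Q)\le\beta\}\le\beta$ for all $\beta\ge0$. Write $d=d_n(Q)$. Since $\widehat d_n\ge\min\{d,\pi_n(Q)\}$,
\[
\{\widehat p^{\,c}_n(\psi(Q))\le\alpha\}\subset\{\pi_n(Q)\le\min(d,\alpha/2)\}\cup\{\widehat p_n(\psi(Q))\le\alpha-2d\}.
\]
If $2d\le\alpha$, the two events on the right have probabilities at most $d$ and $(\alpha-2d)+d$. If $2d>\alpha$, the first has probability at most $\alpha/2$ and the second is empty.

(b) We use two lemmas, which are proved afterwards. Probabilities are outer probabilities where necessary. Expanding $(f-g)^2$ shows that
\begin{equation}\label{e:osc}
\osc_P(h,\eta)\le\osc_Q(h,\eta+4\|P-Q\|_*).
\end{equation}
Call a sequence of random sets $\mathcal C_n\subset\mathcal P$ \emph{tight at $P$} if $\sup_{Q\in\mathcal C_n}\sqrt n\|Q-P\|_*=O_p(1)$ and
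\[
\lim_{\eta\downarrow0}\limsup_n\Pr\Bigl\{\sup_{Q\in\mathcal C_n}\osc_P(\sqrt n(Q-P),\eta)>\varepsilon\Bigr\}=0\qquad\text{for all }\varepsilon>0.
\]
Suprema over the empty set are zero.

\begin{lemma}\label{l:clt}
Let the data follow a sequence $(P_n)$ that is local at $P$ with direction $h$. Then $\sqrt n(\widehat P-P)$ converges weakly to $\G+h$, and the singletons $\{\widehat P\}$ are tight at $P$.
\end{lemma}

\begin{lemma}\label{l:compact}
Let $b_n:\mathcal P\to[0,\infty)$ satisfy $b_n(Q_n)\to0$ for every sequence local at $P$. If $(\mathcal C_n)$ is tight at $P$, then $\sup_{Q\in\mathcal C_n}b_n(Q)\to0$ in probability.
\end{lemma}

Let the data follow a local sequence. Fix $\gamma>0$ and put $\mathcal C_n=\{Q:\pi_n(Q)>\gamma\}$. Then $\widehat d_n\le\max\{\gamma,\sup_{\mathcal C_n}d_n\}$. By Lemma~\ref{l:compact} it suffices to show that $(\mathcal C_n)$ is tight at $P$. We use
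\[
\sqrt n(Q-P)=\sqrt n(\widehat P-P)-\G_{n,Q}.
\]
Every $Q\in\mathcal C_n$ has $\pi_{n,0}(Q)>\gamma/2$. By Markov's inequality and \eqref{e:emp}, it has $T_0(Q)\le C/\gamma$, with $C$ free of $Q$ and $n$. Together with Lemma~\ref{l:clt}, this gives the first tightness condition.

Next, take $l$ with $2^{-l}<\gamma/2$. Every $Q\in\mathcal C_n$ has $\pi_{n,l}(Q)>4^{-l}$. By \eqref{e:eta}, once $n$ exceeds a number depending only on $l$, this forces $T_l(Q)\le1/l$. With probability tending to one, $4\|Q-P\|_*\le\eta_l/2$ on all of $\mathcal C_n$. In that case \eqref{e:osc} yields
\[
\sup_{Q\in\mathcal C_n}\osc_P(\sqrt n(Q-P),\eta)\le\osc_P(\sqrt n(\widehat P-P),\eta)+1/l\qquad(\eta\le\eta_l/2).
\]
Since $l$ can be arbitrarily large, Lemma~\ref{l:clt} gives the second condition. The statement for contiguous sequences follows from the one for $P$. \qed

\subsubsection{Proof of Lemma~\ref{l:clt}}

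The functions in $\F$ are bounded, and their covariances under $P_n$ converge to those under $P$. So the finite-dimensional laws of $\G_{n,P_n}$ converge to those of $\G$ by Lindeberg's theorem. By \eqref{e:emp} and \eqref{e:osc}, the processes are asymptotically equicontinuous for the totally bounded semimetrics of the $L_2(P_i)$. Hence $\G_{n,P_n}$ converges weakly to $\G$ (VW, Theorems 1.5.4 and 1.5.7). Moreover $\|\G_{n,P_n}\|_*=O_p(1)$ by \eqref{e:emp}. Adding $\sqrt n(P_n-P)$ proves both claims. \qed

\subsubsection{Proof of Lemma~\ref{l:compact}}

Fix $\gamma>0$. Consider the constraints
\[
(0)\quad\sqrt n\|Q-P\|_*\le M,\qquad\qquad(j)\quad\osc_P(\sqrt n(Q-P),\delta_j)\le1/j\quad(j\ge1).
\]
By tightness we can choose $M$ and $\delta_j>0$ so that, for each $j\ge0$, the probability that some $Q\in\mathcal C_n$ violates $(j)$ has upper limit at most $\gamma2^{-j}$. We claim that there is an $l$ such that $b_n(Q)\le\gamma$ whenever $n\ge l$ and $Q$ satisfies $(0),\dots,(l)$. The claim gives $\limsup_n\Pr(\sup_{\mathcal C_n}b_n>\gamma)\le2\gamma$, which proves the lemma.

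Suppose the claim fails. Then along a subsequence there are $Q_n$ with $b_n(Q_n)>\gamma$ that satisfy each fixed constraint eventually. The functions $h_n=\sqrt n(Q_n-P)$ are uniformly bounded and $\F$ is countable. So they converge pointwise to some $h$ along a further subsequence. The limit satisfies $\osc_P(h,\delta_j)\le1/j$ for all $j$, so $h\in\mathbb D_P$. Using a finite $\delta_j^{1/2}$-net of $\F$ in each $L_2(P_i)$, we get $\limsup_n\|h_n-h\|\le2/j$ for all $j$. Thus $(Q_n)$ is local at $P$, which contradicts $b_n(Q_n)>\gamma$. \qed

\subsection{Proof of Theorem~\ref{t:delta} and Corollary~\ref{c:local}}

By Theorem~\ref{t:cal}, we have to show that $d_n(Q_n)\to0$ for every local sequence $(Q_n)$. Let $h$ be its direction and let the data follow $Q_n$. By Lemma~\ref{l:clt} and the delta method (VW, Theorem 3.9.4), $\Delta_n(\psi(P))$ converges weakly to $\dot\psi(\G)+\dot\psi(h)$. By Assumption~\ref{a:diff}, $\sqrt n\{\psi(Q_n)-\psi(P)\}\to\dot\psi(h)$. Therefore
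\begin{equation}\label{e:reg}
\Delta_n(\psi(Q_n))\text{ converges weakly to }\dot\psi(\G).
\end{equation}

The next step is the triangular array argument for the bootstrap (Beran, 1984). In the bootstrap case let $b_n(Q)$ be the Kolmogorov distance between $\mathcal L_n(Q)$ and the law of $\Gamma(\dot\psi(\G))$. In the Wald case let $b_n(Q)$ be the norm of $\Sigma_n(Q)-\Sigma$. Since \eqref{e:reg} holds for every local sequence, $b_n$ tends to zero along every local sequence. Here we use P\'olya's theorem in the first case and the uniqueness of the limiting medians in the second. Lemmas~\ref{l:clt} and~\ref{l:compact} now give $b_n(\widehat P)\to0$ in probability under $Q_n$. By \eqref{e:reg} and Slutsky's lemma, $\widehat p_n(\psi(Q_n))$ converges in law to the uniform distribution. By P\'olya's theorem, $d_n(Q_n)\to0$.

In the Wald case we have also shown that $S_n(\psi(P))$ converges in law to $\chi^2_r(\delta)$, which has no atoms, and that $S_n(\theta)\to\infty$ in probability for $\theta\ne\psi(P)$. As $\widehat d_n\to0$ in probability, the corollary follows. \qed

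\subsection{Proof of Theorem~\ref{t:price}(a) and (c)}

From now on $n$ is large and $\phi$ is the standard normal density. The constants $c,C$ and all $O$- and $o$-terms are uniform in $F$ and in the pilot sample. In Lemmas~\ref{l:screen}--\ref{l:var} the constants do not depend on $C_0$, although the required sample size may.

We use the approximation of Koml\'os, Major and Tusn\'ady (1975), abbreviated KMT. For the empirical distribution function $\widehat U$ of $N$ independent uniform variables there is, on an extended probability space, a Brownian bridge $B^\circ$ with
\[
\Pr\Bigl\{\sup_t|N(\widehat U(t)-t)-N^{1/2}B^\circ(t)|>C\log N+x\Bigr\}\le Ce^{-cx}\qquad(x>0).
\]

\emph{Kernels.} Define the even function $K_\lambda$ by $\FT K_\lambda(\omega)=\chi(\omega/\lambda)$. Then $\int K_\lambda=\int w_i=1$. The function $A$ is even, and $\FT A$ is supported in $\Lambda/2\le|\omega|\le4J$, where it is bounded by $|\omega|^{-1/3}\le1$. Bounding the derivatives of the Fourier transforms, and using $e^{2\Lambda^2}=n^{0.005}$, gives
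\begin{equation}\label{e:decay}
|A|\le CJ\rho,\qquad|w_i|+|w_i'|\le CR\rho.
\end{equation}
We also have $\rho(R/2)\le Cn^{-5}$, $\rho*\rho\le C\rho$, $|\rho'|+|\rho''|\le C\rho$, and
\begin{equation}\label{e:peetre}
c\rho(x)\rho(y)\le\rho(y-x)\le C\rho(y)/\rho(x).
\end{equation}
The vector $a=(a_1,\dots,a_k)'$ has length one. For $b\in\R$ let $Z^b\sim N(ba,I_k-aa')$. Taking Fourier transforms shows that
\begin{equation}\label{e:deconv}
Ew_i(y-Z_i^b)=K_\Lambda(y-a_i(b-z)).
\end{equation}

\emph{Centering.} Condition on the pilot sample and fix quantiles $q_i$. Subtracting $q_i$ from group $i$, for all $i$, leaves $\Omega_n$ unchanged and lowers $T$ by $t=\psi/\tau$. So we may assume $q_i=0$ and study the event
\[
\Omega_n\cap\{T-C_0r_n>z-t\}.
\]
Put $H_i=E\widehat H_i$, so that $H_i(0-)\le0\le H_i(0)$. Let $I=[-R,R]$ and
\[
G_i(y)=\widehat H_i(y)-\widehat H_i(0)-y,\qquad g_i=EG_i.
\]
Call $F$ \emph{tame} if, for every $i$, we have $|g_i|\le3\zeta$ on $I$ and every closed interval of length $1/J$ in $I$ has $H_i$-mass at most $3/J$. In that case $H_i(0)\le3/J$, and $I$ has $H_i$-mass at most $9R$. Let $\nu_i$ be the restriction of the measure $dH_i$ to $I$, and define
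\begin{gather*}
\En_i(x)=\int\rho(y-x)(A*\nu_i)(y)^2\,dy,\qquad e=\mu\sum_i\En_i(0),\\
\mathcal B(b)=\sum_ia_i\int_IK_\Lambda(y-a_i(b-z))g_i(y)\,dy+\mu\sum_iE\,\En_i(Z_i^b).
\end{gather*}
The number $e$ measures the roughness of $F$ near the quantiles. The proof rests on three lemmas.

\begin{lemma}\label{l:screen}
If $F$ is not tame, then $\Pr(\Omega_n)=o(1)$.
\end{lemma}

\begin{lemma}\label{l:exp}
Let $F$ be tame and put $\epsilon_n=e^2+n^{-1/6}e+r_n$. For all $b\in\R$,
\[
-C\epsilon_n-\Pr(\Omega_n^c)\le\Pr(\Omega_n,\,T-C_0r_n>b)-\Phi(-b)+\phi(b)\{\mathcal B(b)+C_0r_n\}\le C\epsilon_n.
\]
Moreover, for every $e_0>0$ and all sufficiently large $n$, every tame $F$ with $e>e_0$ satisfies $\Pr(\Omega_n,\,T>z)\le\alpha$.
\end{lemma}

\begin{lemma}\label{l:bias}
If $F$ is tame, then $\mathcal B(z)\ge ce-Cr_n$.
\end{lemma}

\emph{Level.} Under $\mathcal H_0$ we can choose the quantiles so that $t\le0$. It therefore suffices to bound the probability for $t=0$. Lemma~\ref{l:screen} handles the $F$ that are not tame. For tame $F$, Lemmas~\ref{l:exp} and~\ref{l:bias} give the bound
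\[
\alpha-\phi(z)(ce+C_0r_n)+C(e^2+n^{-1/6}e+r_n).
\]
Choose $e_0$ small and $C_0$ large. For large $n$ the bound is then at most $\alpha$ whenever $e\le e_0$. The case $e>e_0$ is covered by the last part of Lemma~\ref{l:exp}. So the test is valid, conditionally on any pilot sample.

\emph{Power.} Let $F\in\mathcal S$ and $\gamma_i=f_i(q_i)/\bar f_i-1$. With probability $1-O(1/n)$ the pilot quantile is within $C(\log n/m)^{1/2}$ of $q_i$, by Hoeffding's inequality. Apply Bernstein's inequality to all intervals within $2m^{-1/3}$ of $q_i$ whose endpoints lie on a grid of mesh $1/m$. With the Lipschitz condition this gives, with probability $1-O(1/n)$,
\[
|\gamma_i|\le Cm^{-1/3}(\log n)^{1/2}\le n^{-0.215}.
\]
Fix such a pilot sample. On $[-4R,4R]$ the function $H_i$ has density $1+\gamma_i+O(Rn^{-1/2})$, and $H_i(0)=0$. In particular $F$ is tame.

Now use Bernstein's inequality on a grid of mesh $1/(4J)$ in $[-4R,4R]$. With probability $1-O(1/n)$, each grid cell has $\widehat H_i$-mass at most $1/(3J)$, we have $|G_i|\le\zeta/4$ on $[-3R,3R]$, and $|\widehat H_i(0)|\le\log n$. These facts imply $|\widehat y_i+\widehat H_i(0)|\le\zeta/4$, and then (S1) and (S2). Thus $\Pr(\Omega_n^c)=O(1/n)$.

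The density of $\nu_i$ is $(1+\gamma_i)1_I$ plus a function with squared $L_2$-norm $O(R^3/n)$. Convolution with $A$ does not increase $L_2$-norms. Since $\int A=0$, \eqref{e:decay} gives $|A*1_I|\le n^{-4}$ on $[-R/2,R/2]$, and $|A*1_I|\le CJ$ everywhere. Hence $e\le C\mu R^3/n=o(r_n)$. By \eqref{e:peetre}, the second sum in $\mathcal B(b)$ contributes $O(e)$ to $\phi(b)\mathcal B(b)$.

For the first sum take $b=z-t$, and note that $g_i(y)=\gamma_iy+O(R^2n^{-1/2})$ on $I$. If $|t|\le\log n$, the sum equals $-t\bar\gamma+O(n^{-0.48})$, where $\bar\gamma=\sum_ia_i^2\gamma_i$. If $|t|>\log n$, the sum is bounded and $(1+|t|)\phi(b)=O(1/n)$. In both cases Lemma~\ref{l:exp} shows that the rejection probability is
\begin{equation}\label{e:power}
\Phi(t-z)+\phi(t-z)(t\bar\gamma-C_0r_n)+O(r_n).
\end{equation}
On the other hand, $\sigma_n^2=\tau^2\sum_i(N_i/n_i)a_i^2(1+\gamma_i)^{-2}$. So $\psi/\sigma_n=t\{1+\bar\gamma+O(n^{-0.35})\}$. Taylor's formula gives, uniformly in $t$,
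\[
\Phi(\psi/\sigma_n-z)=\Phi(t-z)+\phi(t-z)t\bar\gamma+O(n^{-0.35}).
\]
Comparing with \eqref{e:power} proves (a).

For (c), set $\mu=0$ and replace $C_0r_n$ by $n^{-0.35}$. The proof of Lemma~\ref{l:exp} then gives the expansion with $\epsilon_n=n^{-0.37}$, see \eqref{e:D1}. So on $\mathcal S$ the remainder in \eqref{e:power} is $O(n^{-0.37})$. Taking $t=0$ yields the level on $\mathcal H_0\cap\mathcal S$, and general $t$ yields the bound on the loss. \qed

\subsubsection{Proof of Lemma~\ref{l:screen}}

We omit the group index. The variables $\widehat H(0)$ and $\widehat H(0-)$ have bounded variances. So $\widehat H(0)\ge-R/2$ and $\widehat H(0-)\le R/2$ with probability $1-o(1)$. Together with (S1), this implies $|\widehat y|\le R$. Indeed, $\widehat y>R$ would give $\widehat H(0)\le\widehat H(\widehat y-R)\le\zeta-R$, and $\widehat y<-R$ would give $\widehat H(0-)\ge R-\zeta$. Then (S1) and (S2) apply on all of $I$. In particular $|G|\le2\zeta$ on $I$.

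If an interval has $H$-mass $v$, its $\widehat H$-mass has variance at most $v/(Ns)\le Cvn^{-1/2}$. Suppose that $|g(y)|>3\zeta$ for some $y\in I$. By Chebyshev's inequality,
\[
\Pr\{|G(y)|\le2\zeta\}\le Cn^{-1/2}(R+|g(y)|)/g(y)^2\le Cn^{-0.09}.
\]
Suppose instead that a closed interval of length $1/J$ in $I$ has $H$-mass $v>3/J$. Its $\widehat H$-mass is at most $2/J$ with probability at most $Cn^{-1/2}/v\le Cn^{-0.1}$. \qed

\subsubsection{Proof of Lemma~\ref{l:exp}}

Let $\Theta(x)=(1+|x|^2)^{251}$. For a continuously differentiable $u$ on $\R^k$ or $\R$, put $\wn u=\sup_x\{|u(x)|+|\nabla u(x)|\}/\Theta(x)$. Let $U_i^\circ$ be defined like $U_i$, but with the sum restricted to pairs of observations in $I$.

\begin{lemma}\label{l:gauss}
Let $Z\sim N(0,I_k)$ and $\wn u<\infty$. For all $b\in\R$,
\[
|\Pr\{a'Z-u(Z)>b\}-\Phi(-b)+\phi(b)Eu(Z^b)|\le C\wn u^2.
\]
\end{lemma}

\begin{proof}
Write $Z=Z^b+Sa$, where $S=a'Z-b$ is independent of $Z^b$. We need the expectation of $1\{S>u(Z)\}-1\{S>0\}$. On $\{|S|>1\}$ this difference vanishes unless $|u(Z)|\ge1$. That has probability at most $\wn u^2E\Theta(Z)^2$.

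For the part on $\{|S|\le1\}$, condition on $Z^b$. Put $v=\wn u\max_{|s|\le1}\Theta(Z^b+sa)$, and let $\phi^*$ be the maximum of $\phi+|\phi'|$ on $[b-1,b+1]$. If $v\le1/2$, the function $s\mapsto s-u(Z^b+sa)$ is strictly increasing on $[-1,1]$. It has a zero $s_0$ with $|s_0|\le v$ and $|s_0-u(Z^b)|\le v^2$. The conditional contribution is then
\[
\Phi(b)-\Phi(b+s_0)=-\phi(b)u(Z^b)+O(\phi^*v^2).
\]
If $v>1/2$, both the contribution and $\phi(b)u(Z^b)$ are $O(\phi^*v^2)$. Finally, $\phi^*Ev^2\le C\wn u^2$ uniformly in $b$.
\end{proof}

\begin{lemma}\label{l:var}
If $F$ is tame, then $EU_i^\circ(x)=\En_i(x)$ and $\mu^2E\wn{U_i^\circ-\En_i}^2\le C(n^{-1/6}e+r_n)$.
\end{lemma}

\begin{proof}
We omit the index $i$. The law of $Y$ restricted to $I$ is $s\nu$, which gives the mean.

Let $f$ be a real Schwartz function whose Fourier transform is supported in $[-4J,4J]$. On an interval of length $1/J$ we have $\sup f^2\le J\int f^2+2\int|ff'|$. Sum over a partition of $\R$ into such intervals, and use tameness and $\|f'\|_2\le4J\|f\|_2$. This yields the Plancherel--P\'olya inequality
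\begin{equation}\label{e:pp}
\int f^2\,d\nu\le27\int f(y)^2\,dy.
\end{equation}
The variance formula for $U$-statistics gives
\[
\operatorname{Var}U^\circ(x)\le\frac4{Ns}\int\Bigl\{\int\mathcal K_x(u,v)\,\nu(dv)\Bigr\}^2\nu(du)+\frac2{N(N-1)s^2}\iint\mathcal K_x^2\,d\nu\,d\nu.
\]
The two prefactors are of order $n^{-1/2}$ and $n^{-1}$. The function in braces is $A*\{\rho(\cdot-x)(A*\nu)\}$. By \eqref{e:pp}, $|\FT A|\le1$ and $\rho\le1$, the first integral is at most $C\En(x)$. For the second, apply \eqref{e:pp} in each variable and then Plancherel's formula. This bounds it by
\[
C\iint|\FT A(\omega)|^2|\FT A(\omega')|^2|\FT\rho(\omega+\omega')|^2\,d\omega\,d\omega'\le C\int|\FT A|^4\le C\Lambda^{-1/3}.
\]
Differentiating in $x$ replaces $\rho$ by $-\rho'$ or $\rho''$, so the same bounds hold for the first two derivatives. Since $\mu^2n^{-1}\Lambda^{-1/3}\le Cr_n$, \eqref{e:peetre} gives
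\[
\mu^2E\{(U^\circ-\En)^{(j)}(x)\}^2\le C\{n^{-1/6}e/\rho(x)+r_n\}\qquad(j=0,1,2).
\]
Sobolev's inequality on unit intervals gives $\wn u^2\le C\sum_{j\le2}\int(u^{(j)})^2\Theta^{-2}$ for functions on $\R$. Integrating the last display completes the proof.
\end{proof}

\emph{Coupling.} Let $\mathcal A$ be generated by the variables $1_I(Y_{ij})$ and $Y_{ij}1_I(Y_{ij})$. Then $U_i^\circ$ and the restriction of $G_i$ to $I$ are $\mathcal A$-measurable. Put $D_i=E\{\widehat H_i(0)\mid\mathcal A\}$. It is a sum of independent terms of size $O(n^{-1/2})$, each constant outside an event of probability $O(Rn^{-1/2})$. Hence
\[
ED_i=H_i(0)=O(1/J),\qquad\operatorname{Var}D_i=O(Rn^{-1/2}).
\]
By Bernstein's inequality, $|D_i|\le\zeta$ with probability $1-O(1/n)$.

Given $\mathcal A$, the number of observations to the left of $I$ is binomial. Its success probability is $p_i+O(Rn^{-1/2})$. With probability $1-O(1/n)$, its number of trials is $N_i\{1+O(Rn^{-1/2})\}$. Apply KMT conditionally on $\mathcal A$, independently in each group. We obtain $Z\sim N(0,I_k)$, independent of $\mathcal A$, such that with probability $1-O(1/n)$
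\begin{equation}\label{e:couple}
|\widehat H_i(0)-D_i+Z_i|\le n^{-0.4},\qquad|D_i|\le\zeta,\qquad|Z_i|\le\log n\qquad(i=1,\dots,k).
\end{equation}

Suppose that \eqref{e:couple} and $\Omega_n$ hold. As in the proof of Lemma~\ref{l:screen}, $|\widehat y_i|\le R$. Then (S1) at $y=0$ gives $|\widehat y_i-Z_i|\le3\zeta$. In particular $|\widehat y_i|\le R/2$. Define the $\mathcal A$-measurable functions
\[
\Xi_1(x)=\sum_ia_i\Bigl\{D_i+\int_Iw_i(y-x_i)G_i(y)\,dy\Bigr\},\qquad
\Xi(x)=\Xi_1(x)+\mu\sum_iU_i^\circ(x_i).
\]
We have $y-\widehat H_i(y)=-\widehat H_i(0)-G_i(y)$ and $|G_i(y)|\le|y|+Cn^{1/2}$. By \eqref{e:decay}, the integral of $w_i(\cdot-\widehat y_i)G_i$ outside $I$ is $O(1/n)$. Also by \eqref{e:decay}, $|\mathcal K_{\widehat y_i}(u,v)|\le CJ^2n^{-5}$ if $u$ or $v$ lies outside $I$. So $\mu|U_i-U_i^\circ|(\widehat y_i)=O(1/n)$. Consequently
\begin{equation}\label{e:T}
T=a'Z-\Xi(\widehat y)+O(n^{-0.4})=a'Z-\Xi(Z)+O(\zeta\wn\Xi+n^{-0.4})\,\Theta(Z).
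\end{equation}

\emph{Moments.} Tameness gives $EG_i(y)^2\le C\zeta^2$ on $I$. By \eqref{e:decay} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:D1}
E\wn{\Xi_1}^2\le CR^3\zeta^2=Cn^{-0.37}.
\end{equation}
Put $\bar\Xi(x)=\mu\sum_i\En_i(x_i)$. By \eqref{e:peetre}, \eqref{e:D1} and Lemma~\ref{l:var},
\begin{equation}\label{e:mom}
\wn{\bar\Xi}\le Ce,\qquad\bar\Xi\ge ce/\Theta,\qquad E\wn{\Xi-\bar\Xi}^2\le C(n^{-1/6}e+r_n).
\end{equation}
Thus $E\wn\Xi^2\le C\epsilon_n$. For $Z^b$ independent of the data, \eqref{e:deconv} gives $E\Xi(Z^b)=\mathcal B(b)+O(1/J)$.

\emph{Conclusion.} Conditionally on $\mathcal A$, apply Lemma~\ref{l:gauss} to the two functions
\[
u=\Xi+C_0r_n\pm C(\zeta\wn\Xi+n^{-0.4})\Theta.
\]
By \eqref{e:T}, they give an upper and a lower bound for the required probability, up to $O(1/n)$ and, for the lower bound, $\Pr(\Omega_n^c)$. Take expectations. Since $\phi(b)E\Theta(Z^b)\le C$, $\zeta\wn\Xi\le\zeta^2+\wn\Xi^2$ and $(C_0r_n)^2\le n^{-0.4}$ for large $n$, the expansion follows.

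Finally, let $e>e_0$. By \eqref{e:mom}, $\wn{\Xi-\bar\Xi}/e\to0$ in probability, uniformly in $F$. So on $\Omega_n$, outside an event of probability $o(1)$, we have $\Xi(\widehat y)\ge ce_0/\Theta(Z)$. By \eqref{e:T} and rotational invariance,
\[
\Pr(\Omega_n,\,T>z)\le\Pr\{Z_1-ce_0/\Theta(Z)\ge z\}+o(1).
\]
The probability on the right is a constant strictly below $\alpha$. \qed

\subsubsection{Proof of Lemma~\ref{l:bias}}

We omit the group index. Put $H^\circ(y)=\nu(-\infty,y]-\nu(-\infty,0]$. Then $g(y)=H^\circ(y)-y$ on $I$, and $|H^\circ(y)|\le3(|y|+1/J)$ on $\R$ by tameness. The latter bound gives $\int K_JH^\circ=O(1/J)$. Since $K_\Lambda$ is even and rapidly decreasing,
\[
\int_IK_\Lambda g=\int(K_\Lambda-K_J)H^\circ+O(1/J)=\int\bar K\,d\nu+O(1/J),\qquad\bar K(y)=\int_y^\infty(K_\Lambda-K_J).
\]
The transform $\FT\bar K(\omega)=\mathrm i\{\chi(\omega/\Lambda)-\chi(\omega/J)\}/\omega$ is supported in $\Lambda\le|\omega|\le2J$. On this set $\FT A(\omega)=|\omega|^{-1/3}$. Hence $\bar K=A*B$, where $\FT B=|\omega|^{1/3}\FT\bar K$. The function $\FT B$ and its first $250$ derivatives are bounded by $C|\omega|^{-2/3}1\{|\omega|\ge\Lambda\}$. By Plancherel's formula, $\int B^2/\rho\le C\Lambda^{-1/3}$. Therefore
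\[
\Bigl|\int\bar K\,d\nu\Bigr|=\Bigl|\int B\cdot(A*\nu)\Bigr|\le C\{\Lambda^{-1/3}\En(0)\}^{1/2}\le C(r_ne)^{1/2}.
\]
By \eqref{e:peetre}, the second sum in $\mathcal B(z)$ is at least $ce$. Altogether,
\[
\mathcal B(z)\ge ce-C(r_ne)^{1/2}-C/J\ge ce/2-C'r_n
\]
for a constant $C'$. \qed

\subsection{Proof of Theorem~\ref{t:price}(b)}

In this proof $s_i=\{p_i(1-p_i)/n_i\}^{1/2}$, $\sigma^2=\sum_is_i^2$ and $a_i=s_i/\sigma$. We keep $R=n^{0.01}$ and $\chi$. Put $\varepsilon=c_0r_n$ and $\beta=1-a_1\varepsilon$, where $c_0\in(0,1]$ is chosen at the end. No constant below depends on $c_0$.

Let a test satisfy the level requirement, and let $\ell$ be its loss. Translating the first group by $\sigma$ turns it into a test $\varphi$ of $\psi\le-\sigma$. Its power is at least $\Phi(1-z)-\ell$ at every $F\in\mathcal S$ with $\psi=0$ and $f_i(q_i)=1$ for all $i$.

\emph{Step 1: two families.} All densities of group $i$ live on $[-p_i,1-p_i]$. Let $\Pr_0$ denote sampling from the uniform densities. Put
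\[
u_1=-u_2=(2s_1/p_*)\{1_{[p_*/2,\,p_*]}-1_{[-p_*,\,-p_*/2]}\},\qquad u_i=0\quad(i\ge3).
\]
Let $v_i$ be zero on $I_i=[-Rs_i,Rs_i]$. Let it equal $-a_is_i/(p_i-Rs_i)$ to the left of $I_i$, and $a_is_i/(1-p_i-Rs_i)$ to the right. All these functions integrate to zero. Using $n_ia_is_i/\{p_i(1-p_i)\}=1/\sigma$, we find
\begin{equation}\label{e:cov}
\varsigma^2:=\sum_in_i\!\int\! u_i^2\in[c,C],\qquad\sum_in_i\!\int\! v_i^2=1+O(Rn^{-1/2}),\qquad\sum_in_i\!\int\! u_iv_i=O(Rn^{-1/2}).
\end{equation}
Fix a real Schwartz function $\xi$ with $\xi(0)=1$ whose Fourier transform is supported in $1\le|\omega|\le2$. Let $\lambda^2=(1+\varsigma^2)\log n$. For $\theta\in\R$ define the ripple
\[
h_\theta(y)=\varepsilon\,\chi(2y/R)\,\xi(\lambda(y-y_\theta)),\qquad y_\theta=\theta-\beta a_1-\varepsilon.
\]
It is supported in $[-R,R]$, and $|h_\theta'(y)|\le C\varepsilon\lambda(1+\lambda|y-y_\theta|)^{-2}$. Hence $x_{\theta\vartheta}=n_1s_1\int h_\theta'h_\vartheta'$ satisfies
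\begin{equation}\label{e:x}
|x_{\theta\vartheta}|\le Cn^{1/2}\varepsilon^2\lambda(1+\lambda|\theta-\vartheta|)^{-2}\le1.
\end{equation}

Let $|\theta|\le\log n$. The alternative $F^\theta$ has densities $1+\theta u_i$. Its quantiles are $\theta s_1,-\theta s_1,0,\dots,0$, and its densities equal one on $(-p_*/2,p_*/2)$. So $F^\theta\in\mathcal S$ and $\psi(F^\theta)=0$.

The null distribution $Q^\theta$ has densities $1+\theta u_i-\beta v_i$, with the extra term $h_\theta'(x/s_1)$ in the first group. These densities are uniformly within $o(1)$ of one, and they are smooth inside the $I_i$. For $|y|\le R$, the first distribution function at $s_1y$ equals
\[
p_1+s_1\{y-\theta+\beta a_1+h_\theta(y)\}.
\]
So the first quantile is $s_1y_\theta$. The second is $-\theta s_1-\beta a_2s_2$, and the others are $-\beta a_is_i$. Thus $\psi(Q^\theta)=-\sigma(\beta+a_1\varepsilon)=-\sigma$, and $\varphi$ has level $\alpha$ at $Q^\theta$.

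\emph{Step 2: likelihood ratios.} Put $M_\theta=\prod_j\{1+h_\theta'(X_{1j}/s_1)\}$. It depends only on the observations inside $I_1$, and
\begin{equation}\label{e:M}
E_0M_\theta=1,\qquad E_0M_\theta M_\vartheta=(1+x_{\theta\vartheta}/n_1)^{n_1}\le1+x_{\theta\vartheta}+x_{\theta\vartheta}^2.
\end{equation}
The likelihood ratios of $F^\theta$ and $Q^\theta$ with respect to $\Pr_0$ are
\[
\prod_{i,j}(1+\theta u_i)(X_{ij})\qquad\text{and}\qquad M_\theta\prod_{i,j}(1+\theta u_i-\beta v_i)(X_{ij}).
\]

Work under $\Pr_0$, and call an event negligible if its probability is $O(e^{-cR})$. Condition on the observations inside the windows $I_i$. Outside a negligible event there are $O(Rn^{1/2})$ of them. The other observations are independent and uniform on the complements of the windows. There, $u_i$ and $v_i$ are centered step functions with total variation $O(n^{-1/2})$. By KMT, the pair
\[
\Bigl(\sum_{i,j}u_i(X_{ij}),\ \sum_{i,j}v_i(X_{ij})\Bigr)
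\]
is, outside a negligible event, within $O(Rn^{-1/2})$ of a conditionally centered Gaussian pair with the same conditional covariance. By \eqref{e:cov}, this covariance is $\operatorname{diag}(\varsigma^2,1)+O(Rn^{-1/2})$. Standardize the Gaussian pair, and use a fresh one if the windows contain too many observations. We obtain standard normal variables $W$ and $S$, independent of each other and of the observations in the windows. Outside a negligible event, the displayed pair is within $n^{-0.45}$ of $(\varsigma W,S)$.

By Hoeffding's inequality, the sums of $u_i^2$, $u_iv_i$ and $v_i^2$ over all observations are within $Rn^{-1/2}$ of their means \eqref{e:cov}, again outside a negligible event. Expand the logarithms to second order. The cubic remainder is $O(n^{-1/2}\log^3n)$. So, outside a negligible event and for all $|\theta|\le\log n$, the two likelihood ratios equal
\[
L_\theta=e^{\theta\varsigma W-\theta^2\varsigma^2/2}\qquad\text{and}\qquad L_\theta\,e^{-\beta S-\beta^2/2}M_\theta
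\]
up to factors $1+O(n^{-0.4})$.

Both of these variables have mean one. By \eqref{e:x} and \eqref{e:M}, their second moments are at most $Ce^{C\log^2n}$. By the Cauchy--Schwarz inequality, their integrals over a negligible event are $O(1/n)$. Any two probability densities satisfy $\int|f-g|=2\int(f-g)_+$. Hence each of the two variables is within $O(n^{-0.4})$ of the corresponding likelihood ratio in $L_1(\Pr_0)$.

\emph{Step 3: mixing.} Average over $\theta\sim N(0,1)$. The range $|\theta|>\log n$ has probability $O(1/n)$. Let $\bar E$ be the expectation under the density $\int L_\theta\phi(\theta)\,d\theta$ with respect to $\Pr_0$. This density changes only the law of $W$. Let $\Pi$ be the law with density proportional to $L_\theta\phi(\theta)$. It is normal, with mean depending on $W$ and variance $1/(1+\varsigma^2)$. With $\bar M=\int M_\theta\,\Pi(d\theta)$, Steps 1 and 2 give
\begin{equation}\label{e:two}
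\bar E\varphi\ge\Phi(1-z)-\ell-Cn^{-0.4},\qquad\bar E\bigl(\varphi\,e^{-\beta S-\beta^2/2}\bar M\bigr)\le\alpha+Cn^{-0.4}.
\end{equation}
Under $\bar E$, the variable $S$ is standard normal and independent of $\bar M$. By \eqref{e:M}, $\bar E\bar M=1$ and
\[
\bar E\{(\bar M-1)^2\mid W\}\le\iint(x_{\theta\vartheta}+x_{\theta\vartheta}^2)\,\Pi(d\theta)\Pi(d\vartheta).
\]
The density of $\Pi$ is bounded. So by \eqref{e:x}, the quadratic term contributes at most $Cn\varepsilon^4\lambda\le Cc_0^4r_n$.

The linear term contributes $n_1s_1\|\int h_\theta'\,\Pi(d\theta)\|_2^2$. Here $\int h_\theta\,\Pi(d\theta)$ is $\varepsilon\chi(2y/R)$ times the convolution of $\xi(\lambda\,\cdot)$ with a normal density of variance $1/(1+\varsigma^2)$. On the frequencies $|\omega|\ge\lambda$ of $\xi(\lambda\,\cdot)$, this convolution multiplies the Fourier transform by a factor of modulus at most $n^{-1/2}$. By Plancherel's formula the contribution is at most $Cn^{1/2}\varepsilon^2\lambda/n\le1/n$. Therefore
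\begin{equation}\label{e:chi}
\bar E(\bar M-1)^2\le Cc_0^4r_n+1/n.
\end{equation}

\emph{Step 4: a second-order Neyman--Pearson bound.} Put $c_\beta=e^{\beta z-\beta^2/2}$, $Y=c_\beta e^{-\beta S-\beta^2/2}$ and $\Psi(x)=\bar E(1-xY)_+$ for $x>0$. Since $Y<1$ exactly when $S>z-\beta$,
\[
\Psi(1)=\Phi(\beta-z)-c_\beta\alpha.
\]
If $f_Y$ is the lognormal density of $Y$, then $\Psi''(x)=x^{-3}f_Y(1/x)\le C$. Now use \eqref{e:two}, the independence of $Y$ and $\bar M$, Taylor's formula at $x=1$, and \eqref{e:chi}:
\begin{align*}
\bar E\varphi&\le c_\beta\alpha+\bar E\{\varphi(1-\bar MY)\}+Cn^{-0.4}\\
&\le c_\beta\alpha+\bar E\Psi(\bar M)+Cn^{-0.4}\le\Phi(\beta-z)+Cc_0^4r_n+Cn^{-0.4}.
\end{align*}
Since $\beta=1-a_1c_0r_n$ and $a_1\ge c$, the first inequality in \eqref{e:two} yields
\[
\ell\ge(cc_0-Cc_0^4)r_n-Cn^{-0.4}.
\]
A sufficiently small $c_0$ completes the proof. \qed

\section*{References}
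\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt\parsep1pt}\small
\item Austern, M. and Mackey, L. (2022). Efficient concentration with Gaussian approximation. arXiv:2208.09922.
\item Bahadur, R. R. and Savage, L. J. (1956). The nonexistence of certain statistical procedures in nonparametric problems. \emph{Ann. Math. Statist.} 27, 1115--1122.
\item Beran, R. (1984). Bootstrap methods in statistics. \emph{Jahresber. Deutsch. Math.-Verein.} 86, 14--30.
\item Berger, R. L. and Boos, D. D. (1994). P values maximized over a confidence set for the nuisance parameter. \emph{J. Amer. Statist. Assoc.} 89, 1012--1016.
\item Chernozhukov, V., Hansen, C. and Jansson, M. (2009). Finite sample inference for quantile regression models. \emph{J. Econometrics} 152, 93--103.
\item Chung, E. and Romano, J. P. (2013). Exact and asymptotically robust permutation tests. \emph{Ann. Statist.} 41, 484--507.
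\item Derumigny, A., Girard, L. and Guyonvarch, Y. (2025). Can we have it all? Non-asymptotically valid and asymptotically exact confidence intervals for expectations and linear regressions. arXiv:2507.16776.
\item Ditzhaus, M., Dobler, D. and Pauly, M. (2020). Inferring median survival differences in general factorial designs via permutation tests. arXiv:2006.14316.
\item Ditzhaus, M., Fried, R. and Pauly, M. (2019). QANOVA: Quantile-based permutation methods for general factorial designs. arXiv:1912.09146.
\item Dutz, D. and Zhang, X. (2025). Limitations of randomization tests in finite samples. arXiv:2512.07099.
\item Goldman, M. and Kaplan, D. M. (2018). Non-parametric inference on (conditional) quantile differences and interquantile ranges, using L-statistics. \emph{Econom. J.} 21, 136--169.
\item Hodges, J. L. and Lehmann, E. L. (1970). Deficiency. \emph{Ann. Math. Statist.} 41, 783--801.
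\item Ingster, Yu. I. and Suslina, I. A. (2003). \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer.
\item Koml\'os, J., Major, P. and Tusn\'ady, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete} 32, 111--131.
\item Loh, W.-Y. (1987). Calibrating confidence coefficients. \emph{J. Amer. Statist. Assoc.} 82, 155--162.
\item McCloskey, A. (2017). Bonferroni-based size-correction for nonstandard testing problems. \emph{J. Econometrics} 200, 17--35.
\item Ming, J., Ramdas, A., Shen, Y., Wang, R. and Waudby-Smith, I. (2026). A triply efficient finite-sample confidence interval for bounded means. arXiv:2607.18661.
\item Pauly, M., Brunner, E. and Konietschke, F. (2015). Asymptotic permutation tests in general factorial designs. \emph{J. R. Stat. Soc. B} 77, 461--473.
\item Romano, J. P. and Wolf, M. (2000). Finite sample nonparametric inference and large sample efficiency. \emph{Ann. Statist.} 28, 756--778.
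\item Romano, J. P. and Wolf, M. (2002). Explicit nonparametric confidence intervals for the variance with guaranteed coverage. \emph{Comm. Statist. Theory Methods} 31, 1231--1250.
\item Silvapulle, M. J. (1996). A test in the presence of nuisance parameters. \emph{J. Amer. Statist. Assoc.} 91, 1690--1693.
\item Stefanski, L. A. and Carroll, R. J. (1990). Deconvoluting kernel density estimators. \emph{Statistics} 21, 169--184.
\item van der Vaart, A. W. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.
\item van der Vaart, A. W. and Wellner, J. A. (1996). \emph{Weak Convergence and Empirical Processes}. Springer.
\end{list}

\end{document}
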